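# Sparsifying sums of PSD matrices up to constant factors, and optimal Cayley sparsifiers for every group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basu, Kothari, Liu and Meka showed that the connectivity threshold of a family of $r$ positive semidefinite $n\times n$ matrices controls its sparsifiability up to a factor $\log n\log r$. We replace this threshold by a multiplicative shattering dimension. This reduces the gap to $O(\log r)$ for unweighted sums and to an absolute constant for weighted sums. We deduce that every weighted Cayley graph on every finite group $G$ has a spectral sparsifier with $O(\varepsilon^{-2}\log|G|)$ generators. This is optimal, and the previous bound for general groups was $O(\varepsilon^{-2}\log^4|G|)$. We also obtain optimal bounds for sparsifying nonlinear codes.

## 1. Introduction

Let $A_1,\dots,A_r$ be real positive semidefinite (PSD) $n\times n$ matrices, not all zero, with repetitions allowed. Write $A(w)=\sum_i w_iA_i$. An *$\varepsilon$-sparsifier* of $w\in\mathbb R^r_{\ge0}$ is a vector $\mu\ge0$ with $\operatorname{supp}\mu\subseteq\operatorname{supp}w$ and
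$$(1-\varepsilon)A(w)\preceq A(\mu)\preceq(1+\varepsilon)A(w).$$
Its size is $|\operatorname{supp}\mu|$. For $\varepsilon\in(0,1)$, let $\operatorname{sp}(\varepsilon)$ be the least $s$ such that every $w\ge0$ has an $\varepsilon$-sparsifier of size at most $s$. Define $\operatorname{sp}_0(\varepsilon)$ in the same way, using only $w\in\{0,1\}^r$.

### 1.1 Previous results

**PSD sums.** De Carli Silva, Harvey and Sato [SHS], extending Batson, Spielman and Srivastava [BSS], proved $\operatorname{sp}(\varepsilon)=O(n/\varepsilon^2)$.

Basu, Kothari, Liu and Meka [BKLM] gave bounds that depend on the family. Call $T\subseteq[r]$ *$\alpha$-minimal* if $\alpha A_i\not\preceq\sum_{j\in T\setminus\{i\}}A_j$ for every $i\in T$. Let $N(\alpha)-1$ be the largest size of such a set. The *connectivity threshold* is $N^*=N(\alpha_*)$, where $\alpha_*=(\sqrt{7/3}-1)/2\approx0.264$. Put $\kappa=\inf_{0<\alpha\le1}N(\alpha)/\alpha$, so that $\kappa\le4N^*$. The main theorem of [BKLM] is
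$$N^*-1\le\operatorname{sp}_0(1/2),\qquad \operatorname{sp}_0(\varepsilon)=O(\varepsilon^{-2}\kappa\log n\log r).\tag{1}$$

Khanna, Putterman and Sudan [KPS] later treated arbitrary sums of nonnegative functions, using a parameter called continuous-valued non-redundancy. Their upper bound loses a factor $\operatorname{poly}(\log r,1/\varepsilon)$. Their general lower bound applies to unbiased randomized schemes rather than to all sparsifiers.

**Cayley graphs.** For general groups, the best known bound is $O(\varepsilon^{-2}\log^4|G|)$ generators, due to [BKLM] and to Hsieh, Lee, Mohanty, Putterman and Zhang [HLMPZ]. Basu, Kothari, Meka and Tudose [BKMT] obtained $O(\varepsilon^{-2}\log|G|)$ for *abelian* groups. They combine the volume method of Reis and Rothvoss [RR] with a symmetry of the character group.

**Codes.** A code $\mathcal C\subseteq\{0,1\}^r$ corresponds to the matrices $A_i=\operatorname{diag}(c_i)_{c\in\mathcal C}$. Its *chain length* $\mathrm{CL}$ is the largest $k$ for which there are coordinates $i_1,\dots,i_k$ and codewords $c^1,\dots,c^k$ with $c^a_{i_a}=1$ and $c^a_{i_b}=0$ for $b>a$. Its *non-redundancy* $\mathrm{NRD}$ is defined in the same way, with $b\ne a$ in place of $b>a$.

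Improving on Brakensiek and Guruswami [BG], Lovett, Meka and Wang [LMW] proved
$$\operatorname{sp}_0(\varepsilon)\le\varepsilon^{-2}\,\mathrm{NRD}\,\log r\cdot\operatorname{poly}(\log(\mathrm{NRD}/\varepsilon),\log\log r).$$
Brakensiek, Guruswami and Putterman [BGP] obtained size $\varepsilon^{-2}\,\mathrm{CL}$ up to polylogarithmic factors.

### 1.2 New results

**Definition.** Let $0<\delta\le1$. A set $T\subseteq[r]$ is *$\delta$-shattered with levels* $\ell_i>0$ if, for every $g\in\{\pm1\}^T$, there is a matrix $X_g\succeq0$ with
$$\operatorname{tr}(A_iX_g)=(1+\delta g_i)\ell_i\qquad\text{for all }i\in T.$$
Let $\Delta$ be the supremum of $\delta^2|T|$ over all $\delta$ and all $\delta$-shattered sets $T$. Let $\Delta_0$ be the same supremum with all levels required to lie in $[1,2]$.

A single nonzero matrix is $1$-shattered, so $1\le\Delta_0\le\Delta\le r$. Shattering is preserved by passing to a subset and by multiplying all levels by a common positive number.

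**Theorem 1.** There is an absolute constant $C$ such that every family satisfies the following.

**(a)** For weighted sums,
$$\Delta/8\ \le\ \sup_{0<\varepsilon<1}\varepsilon^2\operatorname{sp}(\varepsilon)\ \le\ C\Delta .$$

**(b)** For unweighted sums,
$$\Delta_0/32\ \le\ \sup_{0<\varepsilon<1}\varepsilon^2\operatorname{sp}_0(\varepsilon)\ \le\ C\Delta_0\ln(2r/\Delta_0).$$

**(c)** The old and new parameters satisfy
$$(N^*-1)/32\ \le\ \Delta_0\ \le\ 256\,\kappa\ln(2n).$$

For rational input, sparsifiers meeting the upper bounds in (a) and (b) can be found in randomized polynomial time, without knowing $\Delta$ or $\Delta_0$.

Parts (b) and (c) imply the upper bound in (1), and the gap in (b) does not depend on the dimension. Part (a) determines, for each family and up to an absolute constant, the best $D$ in a bound of the form $\operatorname{sp}(\varepsilon)\le D/\varepsilon^2$. We do not claim matching bounds at each individual $\varepsilon$.

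For a finite group $G\ne\{1\}$ and $s\in G$, define the $G\times G$ matrices
$$(R_s)_{a,b}=\mathbf 1[b=as],\qquad U_s=\tfrac12(R_s+R_s^{\mathsf T}),\qquad L_s=I-U_s.$$
The Cayley graph with symmetric weights $w$ has Laplacian $\sum_sw_sL_s$.

**Theorem 2.** The family $(L_s)_{s\in G}$ has $\Delta\le72\ln|G|$. Consequently, every weighted Cayley graph on $G$ has an $\varepsilon$-spectral sparsifier that is a weighted Cayley graph on $O(\varepsilon^{-2}\log|G|)$ of the original generators. It can be found in randomized time polynomial in $|G|$ and the bit length of the input.

**Theorem 3.** Every code has $\Delta=O(\mathrm{CL})$ and $\Delta_0=\Theta(\mathrm{NRD})$. Consequently,
$$\operatorname{sp}(\varepsilon)=O(\varepsilon^{-2}\,\mathrm{CL}),\qquad \operatorname{sp}_0(\varepsilon)=O\big(\varepsilon^{-2}\,\mathrm{NRD}\,\log(2r/\mathrm{NRD})\big).$$

**Theorem 4.** Each of the following holds on a sequence of examples in which $1/\varepsilon$ and the other displayed parameters tend to infinity.

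1. $\operatorname{sp}_0(\varepsilon)=\Omega(\varepsilon^{-2}\log|G|)$ for Cayley graphs, and $\operatorname{sp}_0(\varepsilon)=\Omega(\varepsilon^{-2}\,\mathrm{CL})$ for codes.
2. $\operatorname{sp}_0(\varepsilon)=\Omega(\varepsilon^{-2}\,\mathrm{NRD}\,\log r)$ for codes.
3. $\operatorname{sp}_0(\varepsilon)=\Omega(\varepsilon^{-2}N^*\log n\log r)$ for PSD families.

Item 1 is known from lower bounds for cut sparsifiers (see [BGP]); we include a short proof. Item 2 gives the $\varepsilon^{-2}$ dependence predicted in [LMW], and shows that the logarithm in Theorem 1(b) is needed. Item 3 shows that neither logarithm can be deleted from (1), a possibility raised in [BKLM]. This is why a different parameter is required.

### 1.3 Methods and credit

The parameter $\Delta$ is a multiplicative form of the fat-shattering dimension of Kearns and Schapire. Like Reis and Rothvoss, we shrink the support by repeated partial colorings. Each coloring maximizes a random linear function, an idea of Eldan and Singh.

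Our main step shows that if this procedure fails, then a constant fraction of the support is shattered, with only a constant loss in scale. The step follows the work of Elton, Pajor, and Rudelson and Vershynin on cubes in coordinate projections. Sauer–Shelah arguments were used for sparsification in [BG, KPS].

For Theorem 2, we turn a shattered set into a quantum random access code at each scale, and use an entropy bound of the kind introduced by Nayak. The bounds telescope over all scales to $\ln|G|$.

## 2. Notation and the lower bounds

For $B\succeq0$ and a symmetric matrix $M$ vanishing on $\ker B$, put
$$\|M\|_B=\min\{t\ge0:-tB\preceq M\preceq tB\}=\max\{|\operatorname{tr}(MX)|:X\succeq0,\ \operatorname{tr}(BX)\le1\}.$$
This is the operator norm of $B^{-1/2}MB^{-1/2}$ on the range of $B$. Vectors indexed by a subset of $[r]$ are extended by zero. We write $F|_T$ for the projection of a set $F$ onto the coordinates in $T$.

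**Lemma 5.** Let $T$ be $\delta$-shattered with levels $\ell$. Let $w\ge 0$ have support $T$, and put $B=A(w)$. Then, for all $x\in\mathbb R^T$,
$$\|A(x)\|_B\ge\delta\,\frac{\sum_i\ell_i|x_i|}{\sum_i\ell_iw_i}.$$

*Proof.* Choose signs $g$ with $g_ix_i=|x_i|$. Then
$$2\delta\sum_i\ell_i|x_i|=\operatorname{tr}\big(A(x)(X_g-X_{-g})\big)\le\|A(x)\|_B\operatorname{tr}\big(B(X_g+X_{-g})\big)=2\|A(x)\|_B\sum_i\ell_iw_i.\qquad\square$$

Apply the lemma with $x=\mu-w$, where $\mu$ is an $\varepsilon$-sparsifier of $w$.

* If $w_i=1/\ell_i$, then $\mu$ omits at most $\varepsilon|T|/\delta$ indices of $T$. Hence $\operatorname{sp}(\delta/2)\ge|T|/2$.
* If the levels lie in $[1,2]$ and $w=\mathbf 1_T$, then $\mu$ omits at most $2\varepsilon|T|/\delta$ indices. Hence $\operatorname{sp}_0(\delta/4)\ge|T|/2$.

These give the lower bounds in Theorem 1(a) and (b).

## 3. Cubes in coordinate projections

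We use the standard estimate $\sum_{j\le\beta k}\binom kj\le2^{h(\beta)k}$ for $\beta\le1/2$, where $h$ is the binary entropy. The values we need are
$$h(1/100)<0.081,\qquad h(1/16)<0.34,\qquad h(1/4)<0.82.$$

Let $F\subset\mathbb R^k$ be finite and nonempty. A *box* of $F$ consists of a set $T\subseteq[k]$ and two-element sets $\{u_i,v_i\}$, $i\in T$, such that $\prod_{i\in T}\{u_i,v_i\}\subseteq F|_T$. Its dimension is $|T|$, and $T=\emptyset$ counts as one box. The following lemma is a standard multivalued form of the Sauer–Shelah–Pajor lemma, in the spirit of Natarajan.

**Lemma 6.** The set $F$ has at least $|F|$ boxes.

*Proof.* We induct on $k$, the case $k=0$ being trivial. Split $F$ into nonempty slices according to the last coordinate, and view the slices in $\mathbb R^{k-1}$. A box belonging to exactly $q\ge1$ slices gives $1+\binom q2\ge q$ boxes of $F$: itself, and one extension for each pair of those slices. Different boxes give disjoint collections. So $F$ has at least as many boxes as all its slices together, counted with multiplicity. $\square$

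**Lemma 7.** Let $P\subset\mathbb R^k$ be compact and convex, with $0\in P$ and $P-P\supseteq[-a,a]^k$ for some $a>0$. Then there is $T\subseteq[k]$ with $|T|>k/16$ such that $P|_T$ contains a translate of $[-a/16,a/16]^T$.

*Proof.* Since $P-P$ has nonempty interior, $\operatorname{vol}P>0$. The Rogers–Shephard inequality [RS] states that $\operatorname{vol}(P-P)\le\binom{2k}k\operatorname{vol}P$, which is at most $4^k\operatorname{vol}P$.

Let $\Lambda=\{-a+ja/8:0\le j\le15\}^k$. Then
$$\int_{\mathbb R^k}|P\cap(z+\Lambda)|\,dz=16^k\operatorname{vol}P.$$
The integrand vanishes outside $P-\Lambda\subseteq2(P-P)$, a set of volume at most $8^k\operatorname{vol}P$. So for some $z$, the set $F=P\cap(z+\Lambda)$ has at least $2^k$ points.

The number of possible boxes of $F$ of dimension at most $k/16$ is at most $2^{0.34k}\binom{16}2^{k/16}<2^k$. By Lemma 6, $F$ has a box of larger dimension. Its sides have length at least $a/8$, and its convex hull lies in the corresponding projection of $P$. $\square$

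## 4. The upper bounds

### 4.1 One round

Fix $B\succeq0$, a number $\eta\in(0,1]$, and weights $\mu\ge0$ with $A(\mu)\preceq2B$. Let $S=\operatorname{supp}\mu$ and $m=|S|$, and assume $m\ge100$. For $x\in\mathbb R^S$, define
$$\nu(x)=\Big\|\sum_{i\in S}x_i\mu_iA_i\Big\|_B,\qquad I(x)=\{i:|x_i|>1-\eta\}.$$
Then $\nu$ is a seminorm and $\nu(x)\le2\|x\|_\infty$. Let
$$K=\{x\in[-1,1]^S:\nu(x)\le\eta\}.$$

Call $x\in K$ *near-optimal* for $g\in\{\pm1\}^S$ if $\langle g,x\rangle\ge\max_{y\in K}\langle g,y\rangle-\eta/4$. Call $g$ *bad* if it has a near-optimal point $x$ with $|I(x)|<m/100$.

**Proposition 8.** Suppose at least half of all sign vectors are bad. Then some $T\subseteq S$ with $|T|\ge m/128$ is $(2^{-14}\eta)$-shattered, with levels $\ell_i\ge\eta/(32m\mu_i)$. If $A(\mathbf 1_S)\preceq B$, we can also require $\ell_i\le256/m$.

*Proof.* **Step 1: a large set on which $\nu$ dominates the $\ell_1$ norm.** For each bad $g$, fix a point $x_g$ witnessing that it is bad. There are at most $2^{0.081m}$ possible sets $I(x_g)$. So a single set $I$ occurs for at least $2^{m-1-0.081m}$ bad vectors.

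Since $|I|<m/100$ and $m\ge100$, these vectors have at least $2^{0.899m}$ distinct restrictions to $S\setminus I$. This exceeds $2^{h(1/4)m}$. By Lemma 6, they realize all sign patterns on some set $J\subseteq S\setminus I$ with $|J|>m/4$. We claim that
$$\nu(y)\ge\frac\eta{2m}\|y\|_1\qquad\text{for all }y\in\mathbb R^J.\tag{2}$$

Suppose not. After scaling, there is $y\in\mathbb R^J$ with $\|y\|_1=2m$ and $\nu(y)\le\eta$. Choose a bad $g$ with $I(x_g)=I$ and $\langle g,y\rangle=2m$. Put
$$\theta=\frac\eta{2m},\qquad x'=(1-\theta)x_g+\theta y.$$
Then $\nu(x')\le\eta$. For $i\in I$ we have $y_i=0$, so $|x'_i|\le1$. For $i\notin I$ we have $|x'_i|\le1-\eta+2m\theta=1$. Thus $x'\in K$. But
$$\langle g,x'\rangle-\langle g,x_g\rangle=\theta\big(2m-\langle g,x_g\rangle\big)\ge\theta m=\eta/2,$$
which contradicts near-optimality. This proves (2).

**Step 2: a cube.** Let
$$Q=\big\{(\mu_i\operatorname{tr}(A_iX))_{i\in J}:X\succeq0,\ \operatorname{tr}(BX)\le1\big\}.$$
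This set is convex and contains $0$. It is compact, since $X$ may be restricted to the range of $B$. Its points are nonnegative and have coordinate sum at most $2$.

Because $0\in Q$, the support function of $Q-Q$ at $y\in\mathbb R^J$ satisfies
$$\max_{q\in Q}\langle y,q\rangle-\min_{q\in Q}\langle y,q\rangle\ \ge\ \max_{q\in Q}|\langle y,q\rangle|=\nu(y).$$
By (2), $Q-Q$ therefore contains $[-\eta/(2m),\eta/(2m)]^J$. Lemma 7 gives a set $T_1\subseteq J$ with $|T_1|>m/64$ and a point $z$ such that
$$z+[-b,b]^{T_1}\subseteq Q|_{T_1},\qquad b=\frac\eta{32m}.\tag{3}$$
In particular, $z_i\ge b$ and $\sum_iz_i\le2$.

**Step 3: the levels.** Put $\ell_i=z_i/\mu_i$. Discard the indices with $z_i>512/m$. There are at most $m/256$ of them.

If $A(\mathbf 1_S)\preceq B$, a matrix $X$ representing $z$ shows that $\sum_i\ell_i\le\operatorname{tr}(BX)\le1$. In that case, also discard the at most $m/256$ indices with $\ell_i>256/m$.

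The remaining set $T$ has size at least $m/128$. With $\delta=2^{-14}\eta$, we have $\delta z_i\le b$ for all $i\in T$. By (3), every vector $((1+\delta g_i)z_i)_{i\in T}$ lies in $Q|_T$. Dividing coordinate $i$ by $\mu_i$ shows that $T$ is $\delta$-shattered with levels $\ell$. $\square$

### 4.2 The algorithm

Let $w$ be given and put $B=A(w)$. We may assume $B\ne0$. Fix a parameter $D\ge1$, set $M=2400^2D/\varepsilon^2$, and start with $\mu=w$. While $m=|\operatorname{supp}\mu|$ exceeds $M$, perform the following round.

1. Let $\eta$ be the power of two in $[\sqrt{D/m},\,2\sqrt{D/m})$.
2. Draw uniform signs $g$ and compute a near-optimal $x\in K$. Repeat until $|I(x)|\ge m/100$.
3. Replace $x$ by $-x$ if necessary, so that at least $m/200$ coordinates are below $-1+\eta$. Set those coordinates to $-1$.
4. Replace each $\mu_i$ by $(1+x_i)\mu_i$.

**Accuracy.** A round keeps the weights nonnegative and at most doubles each of them. It multiplies the support size by at most $199/200$. It changes $A(\mu)$ by at most $3\eta$ in $\|\cdot\|_B$, because the rounding in step 3 adds at most $2\eta$ to $\nu(x)$.

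Every round starts with $m>M$. Summing backwards from the most recent round, the total change at any time is at most
$$6\sqrt{D/M}\sum_{j\ge0}(199/200)^{j/2}\le2400\sqrt{D/M}=\varepsilon.$$
So $A(\mu)\preceq2B$ throughout, and any output is an $\varepsilon$-sparsifier of size at most $M$.

It remains to choose $D$ so that fewer than half of the sign vectors are bad in every round. Each trial in step 2 then succeeds with probability greater than $1/2$.

**Weighted sums.** If at least half are bad, Proposition 8 gives
$$\Delta\ge(2^{-14}\eta)^2\,\frac m{128}\ge2^{-35}D.$$
So every $D>2^{35}\Delta$ works. This proves Theorem 1(a).

**Unweighted sums.** Let $w\in\{0,1\}^r$ and $D\ge\Delta_0$. Then $A(\mathbf 1_S)\preceq B$ in every round. Suppose that, after $j$ completed rounds, at least half of the sign vectors in the next round are bad.

At this point $\mu_i\le2^j$ and $D\le m\le r(199/200)^j$. Hence
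$$j\le200\ln(r/\Delta_0),\qquad\log_2(1/\eta)\le\tfrac12\log_2(m/D)\le\ln(r/\Delta_0).$$
The levels given by Proposition 8 lie within a factor $2^{13+j}/\eta$ of one another. So they fall into at most $14+201\ln(r/\Delta_0)$ intervals of the form $[u,2u]$. Keeping the most popular interval and rescaling the levels gives
$$\Delta_0\ge\frac{2^{-35}D}{14+201\ln(r/\Delta_0)}.$$
So every $D>2^{35}\Delta_0\,(14+201\ln(r/\Delta_0))$ works. This proves Theorem 1(b).

**Running time.** There are $O(\log r)$ rounds, and $\eta\ge r^{-1/2}$ in each. The body $K$ lies between $[-\eta/2,\eta/2]^S$ and $[-1,1]^S$. It has a polynomial-time separation oracle, given by testing positive semidefiniteness. The ellipsoid method therefore finds a near-optimal point of $K$ in polynomial time. By optimizing more accurately, shrinking slightly towards $0$ and rounding, we can take its coordinates to be dyadic with $O(\log r)$ bits.

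To avoid knowing $\Delta$ or $\Delta_0$, try $D=1,2,4,\dots$, and abandon a value if some round fails $O(\log r)$ consecutive trials. The search ends by the time $D\ge r$. The output is always a valid sparsifier. With high probability, the search ends no later than the first value of $D$ above the relevant threshold.

## 5. Comparison with the connectivity threshold

We prove Theorem 1(c).

**Upper bound.** Let $T$ be $\delta$-shattered with levels in $[1,2]$. Put $m=|T|$ and $B=A(\mathbf 1_T)$. We use the following estimate from [BKLM]: for every $\tau>0$,
$$|\{i\in T:\|A_i\|_B\ge\tau\}|\le4\kappa/\tau.\tag{4}$$

We recall its proof. We may assume $\tau\le1$. Fix $\alpha\in(0,1]$. For each index $i$ counted in (4), choose $v_i$ with $v_i^{\mathsf T}Bv_i=1$ and $v_i^{\mathsf T}A_iv_i\ge\tau$. Sample these indices independently with probability $\alpha\tau/2$. Delete a sampled $i$ if the other sampled indices $j$ satisfy $\sum_jv_i^{\mathsf T}A_jv_i\ge\alpha\tau$. By Markov's inequality, each index survives with probability at least $\alpha\tau/4$. The survivors form an $\alpha$-minimal set, so there are fewer than $N(\alpha)$ of them. This gives (4).

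Take $\tau=8\kappa/m$. By (4), the set $T'=\{i\in T:\|A_i\|_B<\tau\}$ has at least $m/2$ elements. On the range of $B$, the matrices $M_i=B^{-1/2}A_iB^{-1/2}$ satisfy $\sum_{i\in T'}M_i^2\preceq\tau I$.

The matrix Khintchine inequality [T, Chapter 4] states that, for symmetric matrices of dimension at most $n$ and uniform signs,
$$\mathbb E\Big\|\sum_ig_iM_i\Big\|\le\Big(2\ln(2n)\,\Big\|\sum_iM_i^2\Big\|\Big)^{1/2}.$$
By Lemma 5, every signed sum over $T'$ has norm at least $\delta/4$. Hence $\delta^2/16\le16\kappa\ln(2n)/m$, that is, $\delta^2m\le256\kappa\ln(2n)$.

**Lower bound.** Let $T$ be $\alpha_*$-minimal of size $N^*-1$. For each $j\in T$, choose $v_j$ with
$$v_j^{\mathsf T}A_jv_j=1,\qquad\sum_{i\in T\setminus\{j\}}v_j^{\mathsf T}A_iv_j<0.3.$$
Let $Z_{ij}=v_j^{\mathsf T}A_iv_j$ for $i\ne j$, and let $Z_{ii}=0$. Every column of $Z$ sums to less than $0.3$, so at least half of the rows sum to at most $0.6$. Let $T'$ be the set of these rows, and restrict $Z$ to $T'\times T'$.

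For any $b\in[3/4,5/4]^{T'}$, the map $u\mapsto b-Zu$ is an $\ell_\infty$ contraction of $[0,5/4]^{T'}$ into itself. Its fixed point $u$ gives a PSD matrix $X=\sum_{j\in T'}u_jv_jv_j^{\mathsf T}$ with $\operatorname{tr}(A_iX)=b_i$ for all $i\in T'$. Thus $T'$ is $(1/4)$-shattered with all levels equal to $1$, and $\Delta_0\ge(N^*-1)/32$. This completes the proof of Theorem 1. $\square$

## 6. Cayley graphs

A *state* is a PSD matrix $\rho$ of trace $1$. Its entropy is $\operatorname{Ent}(\rho)=-\operatorname{tr}(\rho\ln\rho)$. In dimension $N$, it lies in $[0,\ln N]$.

**Lemma 9.** Let $\rho_g$ be states indexed by a uniformly random $g\in\{\pm1\}^T$, and let $\bar\rho=\mathbb E\rho_g$. Let $U_s$, $s\in T$, be symmetric matrices of norm at most $1$, and put $b_s=\mathbb E[g_s\operatorname{tr}(U_s\rho_g)]$. Then
$$\operatorname{Ent}(\bar\rho)-\mathbb E\operatorname{Ent}(\rho_g)\ge\frac12\sum_sb_s^2.$$

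*Proof.* By continuity we may assume that $\bar\rho$ is positive definite. Put $H_g=\ln\bar\rho+\sum_sg_sb_sU_s$. The Gibbs variational inequality states that $\operatorname{tr}(\rho H)+\operatorname{Ent}(\rho)\le\ln\operatorname{tr}e^H$ for every state $\rho$ and symmetric $H$. Apply it to $\rho_g$ and $H_g$, average, and use Jensen's inequality:
$$-\operatorname{Ent}(\bar\rho)+\sum_sb_s^2+\mathbb E\operatorname{Ent}(\rho_g)\le\ln\mathbb E\operatorname{tr}e^{H_g}.\tag{5}$$

The Golden–Thompson inequality $\operatorname{tr}e^{H+H'}\le\operatorname{tr}(e^He^{H'})$ gives, for any symmetric $H$,
$$\mathbb E_{g_s}\operatorname{tr}e^{H+g_sb_sU_s}\le\operatorname{tr}\big(e^H\cosh(b_sU_s)\big)\le e^{b_s^2/2}\operatorname{tr}e^H.$$
Applying this to one sign at a time, and using $\operatorname{tr}\bar\rho=1$, bounds the right side of (5) by $\frac12\sum_sb_s^2$. $\square$

From now on, $R_s$, $U_s$ and $L_s$ are the matrices of Section 1.2. The next lemma is the only place where the group structure is used. It rests on Schoenberg's observation that Gaussian kernels are PSD.

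**Lemma 10.** For every $X\succeq0$ and every state $\rho$ on $\mathbb R^G$, there is a state $\rho'$ with $\operatorname{Ent}(\rho')\ge\operatorname{Ent}(\rho)$ and
$$\operatorname{tr}(U_s\rho')=e^{-\operatorname{tr}(L_sX)}\operatorname{tr}(U_s\rho)\qquad\text{for all }s\in G.$$

*Proof.* Put $\psi(s)=\operatorname{tr}(L_sX)$. Since $R_a^{\mathsf T}R_b=R_{a^{-1}b}$,
$$\psi(a^{-1}b)=\tfrac12\|R_aX^{1/2}-R_bX^{1/2}\|_F^2.$$
So $\Phi_{a,b}=e^{-\psi(a^{-1}b)}$ is a Gaussian kernel matrix. It is PSD and has unit diagonal. By the Schur product theorem, the entrywise product $\rho'=\Phi\circ\rho$ is a state.

Since $\psi(s)=\psi(s^{-1})$, the matrix $\Phi$ equals $e^{-\psi(s)}$ on the support of $U_s$. This gives the trace identity.

Let $(u_j)$ and $(v_i)$ be orthonormal eigenbases of $\rho$ and $\rho'$. The map $Y\mapsto\Phi\circ Y$ preserves positivity, the trace and the identity matrix. So the matrix with entries $v_i^{\mathsf T}(\Phi\circ u_ju_j^{\mathsf T})v_i$ is doubly stochastic. It sends the eigenvalue vector of $\rho$ to that of $\rho'$. Concavity of $-x\ln x$ now gives $\operatorname{Ent}(\rho')\ge\operatorname{Ent}(\rho)$. $\square$

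**Proof of Theorem 2.** Let $T\subseteq G$ be $\delta$-shattered, with levels $\ell_s$ and witnesses $X_g$. For $t>0$, define
$$\Gamma(t)=\max\big\{\operatorname{Ent}(\rho):\rho\text{ is a state and }\operatorname{tr}(U_s\rho)\ge e^{-t\ell_s}\text{ for all }s\in T\big\}.$$
The feasible set is compact. It is nonempty, because the projection onto the constant vectors has $\operatorname{tr}(U_s\rho)=1$ for all $s$. Thus $0\le\Gamma(t)\le\ln|G|$.

Fix $t$, and write $u_s=t\ell_s$. Let $\rho$ attain $\Gamma(t)$, and put $p_s=\operatorname{tr}(U_s\rho)\ge e^{-u_s}$. Lemma 10, applied to $\rho$ and $tX_g$, gives states $\rho_g$ with
$$\operatorname{Ent}(\rho_g)\ge\Gamma(t),\qquad\operatorname{tr}(U_s\rho_g)=p_se^{-u_s(1+\delta g_s)}\quad(s\in T).$$
Their average $\bar\rho$ satisfies
$$\operatorname{tr}(U_s\bar\rho)=p_se^{-u_s}\cosh(\delta u_s)\ge e^{-2u_s}.$$
So $\bar\rho$ is feasible at scale $2t$, and $\operatorname{Ent}(\bar\rho)\le\Gamma(2t)$.

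In the notation of Lemma 9,
$$|b_s|=p_se^{-u_s}\sinh(\delta u_s)\ge\delta u_se^{-2u_s}.$$
That lemma therefore gives
$$\Gamma(2t)-\Gamma(t)\ \ge\ \frac{\delta^2}2\sum_{s\in T}\big(t\ell_s\,e^{-2t\ell_s}\big)^2.\tag{6}$$

For each $s$ there is an integer $j$ with $2^j\ell_s\in[1/3,2/3)$. On this interval, $ue^{-2u}>1/6$. Sum (6) over $t=2^j$, with $j$ in a finite range of consecutive integers that contains all these values. The left side telescopes, so
$$\ln|G|\ge\delta^2|T|/72.$$

This proves $\Delta\le72\ln|G|$. Theorem 1(a) now gives a sparsifier $\mu$ of size $O(\varepsilon^{-2}\log|G|)$. Finally, replace $\mu_s$ by $(\mu_s+\mu_{s^{-1}})/2$. This makes the weights symmetric and at most doubles the support. It does not change the Laplacian, because $L_s=L_{s^{-1}}$. $\square$

## 7. Codes

We use Dudley's bound for VC classes (see [V, Section 8.3]). If a family $\mathcal F\subseteq2^T$ has VC dimension at most $v$, where $v\ge1$, then
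$$\mathbb E_g\max_{W\in\mathcal F}\sum_{i\in W}g_i\le C_1\sqrt{v|T|}\tag{7}$$
for an absolute constant $C_1$.

**Proof of Theorem 3.** Let $T$ be $\delta$-shattered, with levels $\ell_i$ and witnesses $X_g$. We choose times $t_i>0$ as follows. To bound $\Delta$, take $t_i=1/\ell_i$. To bound $\Delta_0$, where the levels lie in $[1,2]$, take $t_i=1$. In both cases, $u_i=t_i\ell_i$ lies in $[1,2]$.

For $\tau\in[0,\infty]^{\mathcal C}$, let
$$W(\tau)=\{i\in T:\text{some }c\in\mathcal C\text{ has }c_i=1\text{ and }\tau_c\le t_i\}.$$
Let $\mathcal F$ be the family of all these sets.

Suppose $\mathcal F$ shatters $\{i_1,\dots,i_k\}$ in the VC sense, and order the indices so that $t_{i_1}\le\dots\le t_{i_k}$. For each $a$, some $W(\tau)$ meets this set exactly in $\{i_a\}$. This gives a codeword $c^a$ with $c^a_{i_a}=1$ and $\tau_{c^a}\le t_{i_a}$. Necessarily $c^a_{i_b}=0$ whenever $b\ne a$ and $t_{i_b}\ge t_{i_a}$.

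So $\mathcal F$ has VC dimension at most $v=\mathrm{CL}$. When all times are equal, the same argument allows $v=\mathrm{NRD}$; this case is the observation on unions of codewords used in [BG].

Now draw $g$ uniformly. Given $g$, let the $\tau_c$ be independent exponential variables with rates $(X_g)_{c,c}$, where rate zero means $\tau_c=\infty$. The rates of the codewords with $c_i=1$ sum to $\operatorname{tr}(A_iX_g)$. Hence
$$\Pr[i\in W(\tau)\mid g]=1-e^{-u_i(1+\delta g_i)}.$$
Since $ue^{-u}>1/4$ on $[1,2]$,
$$\mathbb E\sum_{i\in W(\tau)}g_i=\sum_{i\in T}e^{-u_i}\sinh(\delta u_i)\ge\delta|T|/4.$$
By (7), $\delta^2|T|\le16C_1^2v$. Thus $\Delta=O(\mathrm{CL})$ and $\Delta_0=O(\mathrm{NRD})$.

Conversely, a non-redundant set of coordinates is $1$-shattered with levels $1$, so $\Delta_0\ge\mathrm{NRD}$. The sparsifier bounds follow from Theorem 1. $\square$

## 8. Sharpness

We prove Theorem 4. For integers $p,q\ge1$, let $E$ be the edge set of $p$ disjoint copies of $K_{q,q}$. The number of vertices is $d=2pq$. Put $\delta=(2q)^{-1/2}$, so that $|E|=d/(4\delta^2)$.

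Let $Y\subseteq\{0,1\}^E$ be the set of cut vectors. It is a linear code of dimension $d-p$. We claim that
$$\operatorname{conv}Y\supseteq\Big[\frac{1-\delta}2,\frac{1+\delta}2\Big]^E.\tag{8}$$

Since $Y$ is a product over the copies, it suffices to treat $p=1$. Then the vectors $\mathbf 1-2y$ are the matrices $ab^{\mathsf T}$ with $a,b\in\{\pm1\}^q$. For any real $q\times q$ matrix $M$, Khintchine's inequality with Szarek's constant $2^{-1/2}$ gives
$$\max_{a,b}a^{\mathsf T}Mb\ \ge\ \mathbb E_a\sum_v\Big|\sum_ua_uM_{uv}\Big|\ \ge\ 2^{-1/2}\sum_v\Big(\sum_uM_{uv}^2\Big)^{1/2}\ \ge\ \delta\sum_{u,v}|M_{uv}|.$$
Comparing support functions proves (8).

**Item 1.** By (8), the coordinates of $Y$ are $\delta$-shattered with equal levels. Section 2 gives $\operatorname{sp}_0(\delta/4)\ge d/(8\delta^2)$. The codewords in a chain are linearly independent over $\mathbb F_2$, so $\mathrm{CL}\le d$.

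For $G=\mathbb F_2^d$, take the generators $e_u+e_v$ with $uv\in E$. In the character basis their Laplacians are diagonal, with entries $2y_{uv}$ for $y\in Y$. So the same lower bound holds for this Cayley graph.

**Items 2 and 3.** We combine (8) with the geometric chain construction of [BG, LMW]. Fix $\theta\in\{0,1/2\}$ and an integer $H\ge1$. For each $(h,e)\in[H]\times E$, take $2^h$ copies of a diagonal matrix $A_{h,e}$. Its diagonal is indexed by $(j,y)\in[H]\times Y$, with entries
$$A_{h,e}(j,y)=\begin{cases}0&j<h,\\ \theta+(1-\theta)y_e&j=h,\\ 1&j>h.\end{cases}$$

Let $\varepsilon=\delta/16$, and consider an $\varepsilon$-sparsifier of the sum of all these matrices. Fix $j$, and let $Z$ be the set of edges $e$ for which the sparsifier uses no copy of $A_{j,e}$.

By (8), there are two distributions on $Y$ with means $\frac12\mathbf 1\pm\frac\delta2\mathbf 1_Z$. Average the diagonal entries $(j,y)$ under each of them. The two averages of the sparsifier are equal. The two averages of the full sum differ by at least $\delta2^{j-1}|Z|$, and each is at most $2^{j+1}|E|$. Hence
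$$\delta\,2^{j-1}|Z|\le\varepsilon\,2^{j+2}|E|,$$
so $|Z|\le|E|/2$. Summing over $j$, the sparsifier has size at least
$$\frac{H|E|}2=\frac{Hd}{2048\,\varepsilon^2}.\tag{9}$$

For $\theta=0$, the family is a code. A codeword with a $1$ in layer $h$ equals $1$ on every lower layer, so a non-redundant set lies in a single layer. On one layer the code is $Y$ with repeated coordinates, because $Y$ contains both the zero vector and the all-ones vector. Thus $\mathrm{NRD}=d-p$. If $2^H\ge|E|$, then $\log r=O(H)$, and (9) proves item 2.

For $\theta=1/2$, we have $\frac12A_{h',e'}\preceq A_{h,e}$ whenever $h\le h'$. So no $\alpha_*$-minimal set contains two of these matrices. Place $k$ copies of the family on disjoint diagonal blocks. The resulting family has
$$N^*=k+1,\qquad n\le kH2^d,\qquad r\le k2^{H+1}|E|.$$
By (9), every $\varepsilon$-sparsifier of its sum has size at least $kHd/(2048\varepsilon^2)$. Whenever $kH\le2^d$ and $k|E|\le2^H$, we have $\log n=O(d)$ and $\log r=O(H)$. These conditions hold, for example, when $k=H=d$ is large. This proves item 3. $\square$
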